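# Positively pinched collapse of $S^2\times S^3$: a counterexample to the Klingenberg–Sakai conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a constant $\delta>0$ and a sequence of Riemannian metrics on $S^2\times S^3$ with $\delta\le\sec\le1$ whose injectivity radii and volumes tend to zero. This disproves the conjecture of Klingenberg–Sakai and Yau, in the lowest possible dimension. We first construct a positively curved metric on $S^2\times S^3$ with a nowhere vanishing Killing field. We then vary a circle inside a fixed torus acting on $S^3\times S^3$.

## 1. Introduction

A metric is *$\delta$-pinched* if $0<\delta\le\sec\le1$.

**Conjecture** (Klingenberg–Sakai [KS2]). *For every closed simply connected manifold $M$ and every $\delta>0$ there is $i_0(M,\delta)>0$ such that every $\delta$-pinched metric on $M$ has injectivity radius at least $i_0(M,\delta)$.*

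A stronger form, attributed to Klingenberg–Sakai and Yau, asks for a bound depending only on $\delta$ and the homotopy type of $M$; see [R, §4]. Both forms are false.

**Theorem A.** *There are constants $\delta,C>0$ and smooth metrics $g_j$, $j\ge1$, on $S^2\times S^3$ such that*
$$\delta\le\sec_{g_j}\le1,\qquad \operatorname{inj}(g_j)\le C/j,\qquad \operatorname{vol}(g_j)\le C/j .$$
*The metric $g_j$ has a closed geodesic of length at most $C/j$. The sequence converges in the Gromov–Hausdorff sense to a four-dimensional Riemannian orbifold.*

### Previous results

The conjecture was known to hold in the following cases:

- in even dimensions (Klingenberg [K]) and in dimension three (Burago–Toponogov [BT]);
- for $\delta\ge1/4$ (Cheeger–Gromoll [CG], Klingenberg–Sakai [KS1]) and for $\delta$ slightly below $1/4$ (Abresch–Meyer [AM]);
- when $\pi_2(M)$ is finite (Fang–Rong [FR], Petrunin–Tuschmann [PT]);
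- for metrics whose distance functions are bounded above by a fixed metric on $M$ (Petrunin–Rong–Tuschmann [PRT]).

It is also shown in [PRT] that a continuous family of $\delta$-pinched metrics on $M$ cannot converge to a space of lower dimension. By the results above, both the dimension and the second Betti number in Theorem A are as small as possible.

Uniformly pinched collapsing sequences occur among the seven-dimensional Aloff–Wallach and Eschenburg spaces [AW, E], but they run through infinitely many homotopy types. On the fixed manifold $S^2\times S^3$, collapse with bounded sectional curvature and pinched positive *Ricci* curvature goes back to Wang–Ziller [WZ].

Positive sectional curvature on $S^2\times S^3$ was obtained only recently, by Guo, Fang and Lu [GFL], after the work of Brendle and Hung [BH] on $S^2\times S^2$. The preprint [GD] gives positively curved metrics on $S^2\times S^3$ with $\operatorname{vol}/\operatorname{diam}^5\to0$. As far as we know, no uniform pinching is obtained there.

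### The method

We use the idea of Kapovitch, Petrunin and Tuschmann [KPT]. The quotients of one manifold by varying subtori of one torus have uniformly controlled curvature, by an observation of Eschenburg [E]. For a well-chosen action, the topology of the quotients can be controlled at the same time. In [KPT] this is done in nonnegative curvature. To do it in positive curvature we need a new metric.

Let $E=S^3\times S^3\subset\mathbb C^2\times\mathbb C^2$, with points $(z,w)=(z_0,z_1,w_0,w_1)$. Consider the commuting vector fields
$$K=(iz,-3iw),\qquad W=(0,iw),\qquad V=(iz_0,-iz_1,iw_0,-iw_1).$$
The field $K$ generates a free circle action. Let $P$ be the quotient. Then $W$ generates a free circle action on $P$, with quotient $S^2\times S^2$.

If $aK+bV$ vanishes at some point, then $|b|=|a|$ and $|b|=3|a|$, so $a=b=0$. Thus $K$ and $V$ are everywhere independent, and $V$ induces a nowhere vanishing field on $P$.

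**Theorem B.** *The manifold $P\cong S^2\times S^3$ has a metric of positive sectional curvature for which $V$ is a Killing field.*

The source of positivity is the mechanism of [GFL]. One shrinks the fibres of a circle bundle over the Cheeger–Müter metric [C, M] on $S^2\times S^2$, adds a tensor that varies along the fibres, and applies the Gauss equation on the flat tori. The use of a higher-order correction of the metric, and the analysis of planes near the flat ones, follow the general scheme of [BH].

The bundle in [GFL] has Euler class $(1,1)$, and on it the analogue of $V$ has zeros. Our bundle has Euler class $(3,1)$ up to signs. We replace the tensor of [GFL], which is parallel along the flat tori, by $V$-invariant tensors that satisfy only the Codazzi equation there. These gain curvature only on average, and a second correction makes the gain pointwise. Our proofs do not rely on any result of [BH], [GFL] or [GD].

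## 2. Theorem B implies Theorem A

Let $G$ be the metric of Theorem B. The form $\omega=\operatorname{Im}(\bar z_0dz_0+\bar z_1dz_1)$ is invariant under $K$ and $V$, and $\omega(K)=1$. Give $E$ the metric $\hat G=\mathrm{pr}^*G+\omega^2$. Then $\mathrm{pr}\colon E\to P$ is a Riemannian submersion, and the torus $T^2$ generated by $K$ and $V$ acts isometrically with finite stabilizers.

**Curvature.** The Killing field $K_\tau=K+\tau V$ has no zeros. For a plane $\sigma\perp K_\tau$ with orthonormal basis $X,Y$, put
$$\kappa(\tau,\sigma)=\sec_{\hat G}(\sigma)+3\,\frac{\langle\nabla_XK_\tau,Y\rangle^2}{|K_\tau|^2}.$$
By O'Neill's formula, this is the sectional curvature of the local quotient by $K_\tau$. It is continuous on the compact set $\{(\tau,\sigma):|\tau|\le1,\ \sigma\perp K_\tau\}$ and positive where $\tau=0$. Hence there are $\tau_0,\kappa_-,\kappa_+>0$ with
$$\kappa_-\le\kappa(\tau,\sigma)\le\kappa_+\qquad\text{for }|\tau|\le\tau_0. \tag{2.1}$$

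**Topology.** Let $N\ge1/\tau_0$ be an even integer. The circle generated by $NK+V$ has weights $N+1,\ N-1$ on $z$ and weights $-3N+1,\ -3N-1$ on $w$. A common divisor of a $z$-weight and a $w$-weight is odd and divides $4$. So this circle acts freely. Let $M_N$ be the Riemannian quotient. By (2.1), $\kappa_-\le\sec_{M_N}\le\kappa_+$.

The homotopy sequence gives $\pi_1(M_N)=0$ and $H_2(M_N)=\pi_2(M_N)=\mathbb Z$. The bundle $TM_N\oplus\mathbb R^3$ is the sum of the four complex line bundles associated with the weights. The sum of the weights is even, so $M_N$ is spin.

Closed simply connected spin five-manifolds are classified up to diffeomorphism by $H_2$ (Smale [S]). Therefore $M_N\cong S^2\times S^3$. The same argument, with weights $(1,1,-3,-3)$, gives $P\cong S^2\times S^3$.

**Collapse.** The fibres of $E\to M_N$ have length at least $cN$ for some $c>0$. Hence $\operatorname{vol}(M_N)=O(1/N)$.

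The field $K$ induces a nowhere vanishing Killing field on $M_N$ with $2\pi$-periodic flow. It equals the field induced by $-V/N$, so all its orbits have length $O(1/N)$. The orbit through a maximum point of its norm is a closed geodesic. Hence $\operatorname{inj}(M_N)=O(1/N)$. The space of these orbits is the orbifold $E/T^2$ for every $N$, so $M_N\to E/T^2$.

Multiplying all the metrics by $\kappa_+$ and reindexing gives Theorem A, with $\delta=\kappa_-/\kappa_+$. ∎

## 3. A perturbation criterion

In this section $(P,g)$ is any closed Riemannian manifold with a free isometric circle action, generated by $W$. Write
$$\ell=|W|,\qquad\theta=\ell^{-2}g(W,\cdot),\qquad H=\ker\theta,\qquad\Omega=d\theta,\qquad g=\gamma+\ell^2\theta^2 .$$
A covariant tensor is *horizontal* if it vanishes whenever one argument is $W$. A prime on a tensor denotes its Lie derivative along $W$. Fix a Riemannian distance on the Grassmann bundle $\mathrm{Gr}_2(TP)$.

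Suppose we are given a nonempty family of immersed surfaces, called *flats*. Let $Z$ be the set of their tangent planes. We assume:

**(H1)** Each flat is intrinsically flat, totally geodesic and tangent to $H$. The circle action permutes the flats, and $Z$ is compact.

**(H2)** There is $c>0$ such that $\sec_g(\sigma)\ge c\operatorname{dist}(\sigma,Z)^2$ for all planes $\sigma$.

On a flat we use *affine* coordinates $(t,r)$, meaning that the metric has constant coefficients. For a symmetric 2-tensor $b$, restricted to the flat, put
$$\det b=b_{tt}b_{rr}-b_{tr}^2,\qquad \Lambda b=2\partial_t\partial_rb_{tr}-\partial_r^2b_{tt}-\partial_t^2b_{rr}.$$
The first variation of the Gauss curvature in the direction $b$ is $\Lambda b/(2\det\gamma)$. We call $b$ *Codazzi* on the flat if
$$\partial_rb_{tt}=\partial_tb_{tr},\qquad\partial_rb_{tr}=\partial_tb_{rr}. \tag{3.1}$$
This implies $\Lambda b=0$. Hessians of functions on the flat are Codazzi.

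**Proposition 3.1.** *Assume (H1) and (H2). Let $h,k$ be smooth horizontal symmetric 2-tensors on $P$. Suppose that on every flat $h$ is Codazzi and*
$$\Lambda k-\det h'>0. \tag{3.2}$$
*Define $\ell_\varepsilon>0$ by $\ell_\varepsilon^{-2}=\ell^{-2}+\varepsilon^{-2}$. Then for every sufficiently small $\varepsilon>0$ there is $s_0>0$ such that*
$$g_{\varepsilon,s}=\gamma+sh+\frac{s^2}{2\varepsilon^2}\,k+\ell_\varepsilon^2\theta^2$$
*has positive sectional curvature for $0<|s|<s_0$.*

*Proof.* Assume $\varepsilon\le1$. The positive constants $c_i$ and $C$, and the constants in $O(\cdot)$, do not depend on $\varepsilon$. The constants $C_\varepsilon$ may depend on it.

**Step 0: curvature formulas.** Consider a metric $G=\tilde\gamma+L^2\theta^2$. Here $L$ is a positive invariant function, and $\tilde\gamma$ is horizontal but need not be invariant. Let $E_i$ be the horizontal lifts of coordinate fields on $P/S^1$. Then $[W,E_i]=0$ and $[E_i,E_j]=-\Omega_{ij}W$.

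For horizontal fields $X,Y$, let $D_XY$ be the horizontal part of $\nabla^G_XY$. By the Koszul formula, $D$ does not depend on $L$. Put
$$S=\tfrac12(\tilde\gamma'+L^2\Omega),$$
and define $\hat S\colon H\to H$ by $\tilde\gamma(\hat SX,Y)=S(X,Y)$. The Koszul formula also gives
$$\nabla_{E_i}E_j=D_{E_i}E_j-L^{-2}S_{ij}W,\qquad \nabla_{E_i}W=\nabla_WE_i=\hat SE_i+E_i(\log L)W,$$
and $\nabla_WW=-L\operatorname{grad}L$. Therefore
$$G(R(E_i,E_j)E_k,E_l)=\tilde\gamma([D_{E_i},D_{E_j}]E_k,E_l)-L^{-2}(S_{jk}S_{il}-S_{ik}S_{jl})+\Omega_{ij}S_{kl}.$$

For a horizontal plane $\sigma=\operatorname{span}(X,Y)$, expanding $S$ gives
$$\sec_G(\sigma)=\mathcal K(\tilde\gamma,\sigma)+\frac{\tilde\gamma'(X,Y)^2-\tilde\gamma'(X,X)\tilde\gamma'(Y,Y)-3L^4\Omega(X,Y)^2}{4L^2\,|X\wedge Y|^2_{\tilde\gamma}} . \tag{3.3}$$
Here $\mathcal K$ collects the commutator term and the term $\frac12\Omega(X,Y)\tilde\gamma'(X,Y)$. It is a smooth function of $\sigma$ and the 2-jet of $\tilde\gamma$, and it does not involve $L$.

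In the same way, for horizontal $X,Y,U$,
$$\begin{aligned}G(R(X,Y)W,U)={}&(D_XS)(Y,U)-(D_YS)(X,U)\\&+Y(\log L)S(X,U)-X(\log L)S(Y,U)-L^2\Omega(X,Y)\,U(\log L).\end{aligned} \tag{3.4}$$

For a horizontal plane $\sigma$ and a linear form $\tau\in\sigma^*$ with $|\tau|_\gamma\le1$, let
$$\sigma_\tau=\{X+\tau(X)W:X\in\sigma\}.$$
These planes form a compact neighbourhood of $Z$. On it, write the Taylor expansion in $s$ as
$$\sec_{g_{\varepsilon,s}}(\sigma_\tau)=\kappa_0(\sigma,\tau)+s\,\kappa_1(\sigma,\tau)+s^2\kappa_2(\sigma,\tau)+\cdots,$$
with remainder bounded by $C_\varepsilon|s|^3$. Define $\rho\ge0$ by
$$\rho^2=\operatorname{dist}(\sigma,Z)^2+\varepsilon^4|\tau|^2 .$$

**Step 1: order zero.** The metric $g_{\varepsilon,0}$ is a Cheeger deformation of $g$. It is the Riemannian quotient of the product of $(P,g)$ with a circle whose generating field has norm $\varepsilon$. For $X\in H$, the horizontal lift of $X+aW$ has $P$-component $X+a\ell_\varepsilon^2\ell^{-2}W$.

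By O'Neill's formula and (H2), $g_{\varepsilon,0}$ has positive curvature outside $Z$. Since $1+\ell_\varepsilon^2|\tau|^2\le2$, O'Neill's formula also gives
$$\kappa_0(\sigma,\tau)\ge\tfrac12\sec_g(\sigma_{\tilde\tau}),\qquad\tilde\tau=\frac{\varepsilon^2}{\varepsilon^2+\ell^2}\,\tau .$$
All planes of $Z$ are horizontal, so $\operatorname{dist}(\sigma,Z)+|\tilde\tau|\le C\operatorname{dist}(\sigma_{\tilde\tau},Z)$. Hence (H2) gives
$$\kappa_0\ge c_1\rho^2. \tag{3.5}$$

**Step 2: planes of $Z$.** Let $\sigma\in Z$. Since $\theta$ vanishes on the flats, $\Omega|_\sigma=0$.

Let $b$ be a horizontal symmetric tensor. In the metric $g+sb$, a flat has second fundamental form $O(s)$. By the Gauss equation and (3.3) with $L=\ell$,
$$\partial_s|_{s=0}\,\mathcal K(\gamma+sb,\sigma)=\frac{\Lambda b}{2\det\gamma}.$$
Now apply (3.3) to $g_{\varepsilon,s}$, using $\gamma'=0$, $\Lambda h=0$ and $\ell_\varepsilon^{-2}=\varepsilon^{-2}+\ell^{-2}$. We obtain
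$$\kappa_1(\sigma,0)=0,\qquad\kappa_2(\sigma,0)=\frac{\Lambda k-\det h'}{4\varepsilon^2\det\gamma}+O(1)\qquad(\sigma\in Z).$$
The quotient $(\Lambda k-\det h')/\det\gamma$ is a continuous positive function on the compact set $Z$. So for all $(\sigma,\tau)$,
$$\kappa_2\ge c_2\varepsilon^{-2}-C-C_\varepsilon\rho. \tag{3.6}$$

**Step 3: order one near $Z$.** In (3.3), the terms carrying the factor $L^{-2}$ vanish to second order in $s$. So $\kappa_1(\cdot,0)$ is Lipschitz, uniformly in $\varepsilon$. It vanishes on $Z$, and therefore
$$|\kappa_1(\sigma,0)|\le C\operatorname{dist}(\sigma,Z).$$

Next let $\sigma=\operatorname{span}(X,Y)\in Z$. The $\tau$-derivative of $\sec_G(\sigma_\tau)$ at $\tau=0$ is a linear combination of the components (3.4) with $U\in\sigma$, divided by $|X\wedge Y|^2_{\tilde\gamma}$. For $G=g_{\varepsilon,s}$ we have:

- $\ell_\varepsilon^2$ and $d\log\ell_\varepsilon=\ell_\varepsilon^2\ell^{-3}d\ell$ are $O(\varepsilon^2)$;
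- at $s=0$, $S$ is $O(\varepsilon^2)$ in $C^1$, and $\partial_sS=h'/2$;
- at $s=0$, $D$ and $\partial_sD$ do not depend on $\varepsilon$.

So (3.4) is $O(\varepsilon^2)$ at $s=0$, and its $s$-derivative there is
$$\tfrac12\big[(D_Xh')(Y,U)-(D_Yh')(X,U)\big]+O(\varepsilon^2).$$
The circle permutes the flats isometrically, so $h'$ is Codazzi on every flat. The flats are totally geodesic, so the bracket vanishes. Thus $|\partial_\tau\kappa_1(\sigma,0)|\le C\varepsilon^2$ for $\sigma\in Z$. Taylor's formula now gives, for all $(\sigma,\tau)$,
$$|\kappa_1|\le C\rho+C_\varepsilon\rho^2. \tag{3.7}$$

**Step 4: conclusion.** By (3.5)–(3.7),
$$\sec_{g_{\varepsilon,s}}(\sigma_\tau)\ge c_1\rho^2-C\rho|s|+(c_2\varepsilon^{-2}-C)s^2-C_\varepsilon(\rho+|s|)^3 .$$
For small $\varepsilon$, the quadratic form in $(\rho,|s|)$ is positive definite. Fix such an $\varepsilon$. The curvature is then positive on a fixed open neighbourhood of $Z$ for all small $s\ne0$. On the compact complement of this neighbourhood it is positive at $s=0$ by Step 1, and hence for all small $s$. ∎

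## 4. The background metric

We return to the manifold $P$ of the introduction.

Give $\mathfrak{su}(2)$ the inner product $\frac12\operatorname{Re}\operatorname{tr}(AB^*)$. Then $SU(2)$ is a unit round sphere, and $A\mapsto Az$ is an isometry $\mathfrak{su}(2)\to T_zS^3$. Let $\zeta(z)\in\mathfrak{su}(2)$ be the unit vector with $\zeta(z)z=iz$. The map $\zeta$ is the Hopf map, and $\zeta(az)=a\zeta(z)a^{-1}$ for $a\in SU(2)$.

Give $E\times SU(2)$ the product of the three unit round metrics. The group $SU(2)\times S^1$ acts freely and isometrically by
$$(a,\lambda)\cdot(z,w,x)=(\lambda az,\ \lambda^{-3}aw,\ ax).$$
The map $(z,w,x)\mapsto[x^{-1}z,x^{-1}w]$ identifies the quotient with $P$. Let $g$ be the quotient metric. It is invariant under $W$. It is also invariant under the diagonal action of $SU(2)$, which comes from right translations of $x$. In particular it is invariant under $V$.

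A vector $(Az,Bw,Cx)$, with $A,B,C\in\mathfrak{su}(2)$, is orthogonal to the $SU(2)\times S^1$-orbit exactly when
$$A+B+C=0,\qquad\langle A,\zeta(z)\rangle=3\langle B,\zeta(w)\rangle. \tag{4.1}$$

We define the *flats* to be the surfaces
$$(t,r)\mapsto[e^{tb}z,\ e^{(t+r)b}w],\qquad b\in\mathfrak{su}(2),\quad|b|=1,\quad b\perp\zeta(z),\ b\perp\zeta(w). \tag{4.2}$$

**Lemma 4.1.** *These flats satisfy (H1) and (H2), and the coordinates $(t,r)$ are affine.*

*Proof.* The surface
$$(t_1,t_2)\mapsto(e^{t_1b}z,\ e^{t_2b}w,\ e^{-(t_1+t_2)b})$$
is a linear surface in a product of three geodesics. So it is flat and totally geodesic. By (4.1) it is everywhere orthogonal to the orbits, and it is also orthogonal to $W$. Its projection to $P$ is therefore flat, totally geodesic and orthogonal to $W$. This projection is (4.2), with $t=2t_1+t_2$ and $r=t_2-t_1$.

The triples $(z,w,b)$ in (4.2) form a compact set that is invariant under the flow of $W$. This proves (H1).

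For (H2), let $\sigma$ be a plane at $[z,w]$. Its lift at $(z,w,1)$, orthogonal to the orbit, is
$$\{(Az,Bw,-A-B):(A,B)\in\Pi\},$$
where $\Pi\subset\mathfrak{su}(2)^2$ is a plane satisfying the second equation of (4.1). Such triples $(z,w,\Pi)$ form a compact submanifold of $E\times\mathrm{Gr}_2(\mathfrak{su}(2)^2)$. The plane $\sigma$ is a smooth, hence Lipschitz, function of the triple.

Choose an orthonormal basis $(A_1,B_1),(A_2,B_2)$ of $\Pi$ that diagonalizes the quadratic form $|A|^2$, with $|A_1|\ge|A_2|$. Then $A_1\perp A_2$, $B_1\perp B_2$ and $|B_2|\ge|B_1|$. Define $\nu\ge0$ by
$$\nu^2=|A_1|^2|A_2|^2+|B_1|^2|B_2|^2+|(A_1+B_1)\wedge(A_2+B_2)|^2 .$$
The two lifted vectors have squared length at most $3$, so O'Neill's formula gives $\sec_g(\sigma)\ge\nu^2/9$. It remains to show that $\operatorname{dist}(\sigma,Z)=O(\nu)$, and we may assume that $\nu$ is small.

We have $|A_2|^2,|B_1|^2\le\nu$. Hence $|A_1|,|B_2|\ge\frac12$, and so $|A_2|,|B_1|\le2\nu$. It follows that $A_1$ and $B_2$ have length $1+O(\nu)$, and that $|A_1\wedge B_2|=O(\nu)$.

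Put $b=A_1/|A_1|$. Then $B_2=\pm b+O(\nu)$, so $\Pi$ is within $O(\nu)$ of $\Pi_b=\operatorname{span}\{(b,0),(0,b)\}$. By (4.1), both $\langle b,\zeta(z)\rangle$ and $\langle b,\zeta(w)\rangle$ are $O(\nu)$. By equivariance of $\zeta$, we can move $z$ and $w$ by $O(\nu)$ to points $\tilde z,\tilde w$ with $\zeta(\tilde z),\zeta(\tilde w)\perp b$. The triple $(\tilde z,\tilde w,\Pi_b)$ gives a plane of $Z$. ∎

### Normal form of the flats

Write $b=aJa^{-1}$ with $a\in SU(2)$ and $J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. The condition $J\perp\zeta(z)$ says that $\bar z_0z_1$ is real. So, after a translation of $(t,r)$, every flat is the image in $P$ of
$$z=\lambda\,a\,\mathbf e(t),\qquad w=\mu\,a\,\mathbf e(t+r),\qquad\mathbf e(t)=\begin{pmatrix}\cos t\\\sin t\end{pmatrix}, \tag{4.3}$$
with $(a,\lambda,\mu)\in SU(2)\times S^1\times S^1$. We always use this parametrization. The mean over $t$ at fixed $r$ is denoted by $\langle\,\cdot\,\rangle$.

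We use the following $SU(2)$-invariant functions and forms on $E$:
$$p=\bar z_0w_0+\bar z_1w_1,\qquad q=z_0w_1-z_1w_0,$$
$$\alpha=z_0dz_1-z_1dz_0,\qquad\beta=w_0dw_1-w_1dw_0 .$$
Both forms vanish on $(iz,0)$ and on $(0,iw)$. Along (4.3),
$$p=\bar\lambda\mu\cos r,\qquad q=\lambda\mu\sin r,\qquad\alpha=\lambda^2dt,\qquad\beta=\mu^2(dt+dr). \tag{4.4}$$

### Constructions on the regular set

Let $P^\circ=\{pq\ne0\}$. On a flat this is the set $r\notin\frac\pi2\mathbb Z$. On $P^\circ$ the vectors $\zeta(z)$ and $\zeta(w)$ are independent, so they determine $b$ smoothly, up to sign. Hence the flats foliate $P^\circ$, and their coordinates are unique up to
$$(t,r)\mapsto\pm(t,r)+(t_0,j\pi),\qquad j\in\mathbb Z .$$
Up to a common sign, $\partial_t=(bz,bw)$ and $\partial_r=(0,bw)$ are smooth vector fields on $P^\circ$. They commute with $V$ and $W$, and the flow of $\partial_t$ is $2\pi$-periodic.

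The following operations on $P^\circ$ are therefore well defined, preserve smoothness, and commute with the flows of $V$ and $W$:

- taking the mean $\langle u\rangle$ of a function $u$;
- solving $\partial_t^2v=u$ with $\langle v\rangle=0$, when $\langle u\rangle=0$;
- taking the Hessian of a function along the flats;
- extending a symmetric tensor given along the flats to a horizontal tensor, by $g$-orthogonal projection onto $\operatorname{span}(\partial_t,\partial_r)$.

We regard an even $\pi$-periodic smooth function of $r$ as a function on $P$ by putting $r=\arcsin|q|$. It is smooth on all of $P$ if near each $r_0\in\frac\pi2\mathbb Z$ it is a polynomial in $(r-r_0)^2$.

## 5. Two Codazzi tensors

Call a complex tensor on $E$ *admissible* if:

- it is $V$-invariant;
- it vanishes whenever one argument is $(iz,0)$ or $(0,iw)$;
- pulling it back by $(z,w)\mapsto(\lambda z,\mu w)$ multiplies it by $\lambda^6\mu^2$.

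Taking $\mu=\lambda^{-3}$ shows that admissible tensors descend to $P$. They correspond exactly to the horizontal $V$-invariant tensors $Q$ on $P$ with $Q'=2iQ$.

Define a function on $S^3$ by
$$f(z)=4z_0^2z_1^2\Big(1+i\big(|z_0|^2-|z_1|^2\big)^2\Big).$$
It is $V$-invariant, and $f(\lambda z)=\lambda^4f(z)$. On the flat (4.3) put
$$\varphi(t)=\lambda^6\mu^2f(a\mathbf e(t)),\qquad F=\langle\varphi\rangle .$$
The function $\varphi$ is $\pi$-periodic, and $F$ is constant on each flat.

**Lemma 5.1.** *There is $c_0>0$ such that $|F|^2\ge c_0$ on every flat.*

*Proof.* The curve $z=a\mathbf e(t)$ satisfies $\dot z=(-\bar z_1,\bar z_0)$. Write $x_1=|z_0|^2-|z_1|^2$ and $x_2+ix_3=2z_0z_1$. Then $x_1^2+x_2^2+x_3^2=1$ and
$$\dot x_1=-2x_2,\qquad\dot x_2=2x_1,\qquad\dot x_3=0 .$$
So $(x_1,x_2)$ moves uniformly on a circle of radius $\sqrt{1-x_3^2}$. Averaging $f=(x_2+ix_3)^2(1+ix_1^2)$ gives
$$\lambda^{-6}\mu^{-2}F=\frac{1-3x_3^2}{2}+i\,\frac{(1-x_3^2)(1-5x_3^2)}{8}.$$
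The real and imaginary parts have no common zero in $[-1,1]$. ∎

Fix a smooth even $\pi$-periodic function $\chi_0(r)$ that equals $0$ for $|r|\le\pi/8$ and $1$ for $|r-\pi/2|\le\pi/8$. On each flat, let $v$ be the periodic function of $t+r$ determined by
$$\partial_t^2v=\varphi(t+r+\tfrac\pi2)-\varphi(t+r),\qquad\langle v\rangle=0 .$$

**Lemma 5.2.** *There are smooth admissible symmetric 2-tensors $Q_1,Q_2$ whose restrictions to every flat are*
$$Q_1=\varphi(t)\,dt^2,\qquad Q_2=\varphi(t+r)(dt+dr)^2+\operatorname{Hess}(\chi_0v). \tag{5.1}$$

*Proof.* Products of 1-forms are symmetric products. Take
$$Q_1=f(z)\,\alpha\,(p^2\alpha+q^2\bar\alpha).$$
This tensor is admissible. By (4.4), $p^2\alpha+q^2\bar\alpha=\mu^2dt$ on a flat, so $Q_1$ has the required restriction.

For $Q_2$, put $w^\perp=(-\bar w_1,\bar w_0)$ and
$$Q^+=f(w)\Big(\frac{\bar p}{|p|}\Big)^6\beta^2\quad\text{on }\{p\ne0\},\qquad Q^-=f(w^\perp)\Big(\frac q{|q|}\Big)^6\beta\bar\beta\quad\text{on }\{q\ne0\}.$$
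Both are admissible on their domains. Along (4.3) we have $w^\perp=\bar\mu\,a\,\mathbf e(t+r+\frac\pi2)$. So on a flat,
$$Q^+=\varphi(t+r)(dt+dr)^2,\qquad Q^-=\varphi(t+r+\tfrac\pi2)(dt+dr)^2 .$$
Hence $Q^+$ has the restriction required of $Q_2$ on $\{|q|<\sin\frac\pi8\}$, and $Q^-$ has it on $\{|p|<\sin\frac\pi8\}$.

On $P^\circ$, the function $v$ is the mean-zero solution of $\partial_t^2v=(Q^--Q^+)(\partial_t,\partial_t)$. So it is smooth and admissible there. Adding the extension of $\operatorname{Hess}(\chi_0v)$ to $Q^+$ gives an admissible tensor on $P^\circ$ with the required restriction.

These three open sets cover $P$. Patch the three tensors with a partition of unity consisting of functions of $|q|^2$. Their restrictions to the flats agree on overlaps, so the result satisfies (5.1). ∎

Both tensors in (5.1) are Codazzi on every flat. Put
$$B=\operatorname{Re}(Q_1-Q_2),\qquad\varrho=\operatorname{dist}\big(r,\tfrac\pi2\mathbb Z\big).$$

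**Lemma 5.3.** *On every flat there are smooth functions $\psi(r)$ and $U_0(t,r)$ such that*
$$-\det B=(\operatorname{Re}F)^2+\partial_r^2\psi+U_0,\qquad\langle U_0\rangle=0, \tag{5.2}$$
*and, with $C$ independent of the flat,*
$$|\psi|\le C\varrho^2,\qquad|\partial_r\psi|\le C\varrho,\qquad|\partial_r^2\psi|+|U_0|\le C. \tag{5.3}$$
*They define smooth $V$-invariant functions on $P^\circ$.*

*Proof.* By (5.1),
$$B_{tt}=\operatorname{Re}\big[\varphi(t)-(1-\chi_0)\varphi(t+r)-\chi_0\varphi(t+r+\tfrac\pi2)\big],\qquad\langle B_{tr}\rangle=-\operatorname{Re}F .$$
So $\langle B_{tt}\rangle=0$. Since $\varphi$ is $\pi$-periodic, $B_{tt}=0$ whenever $r\in\frac\pi2\mathbb Z$.

Let $y$ be the function on the flat with $\partial_ty=B_{tt}$ and $\langle y\rangle=0$. It also vanishes for $r\in\frac\pi2\mathbb Z$. The Codazzi equations (3.1) give
$$B_{tr}=\partial_ry-\operatorname{Re}F,\qquad\partial_tB_{rr}=\partial_r^2y .$$
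Integrating by parts in $t$, we get
$$\langle B_{tr}^2-B_{tt}B_{rr}\rangle=(\operatorname{Re}F)^2+\langle(\partial_ry)^2\rangle+\langle y\,\partial_r^2y\rangle=(\operatorname{Re}F)^2+\partial_r^2\psi,$$
where $\psi=\frac12\langle y^2\rangle$. Define $U_0$ by (5.2).

All these functions are periodic in $(t,r)$ and depend smoothly on $(t,r,a,\lambda,\mu)$. The parameters range over a compact set, and $y$ vanishes where $\varrho=0$. This gives (5.3).

Reversing the coordinates changes only the sign of $y$. So $\psi$ and $U_0$ are well defined on $P^\circ$. They are smooth and $V$-invariant by the constructions of Section 4. ∎

## 6. Proof of Theorem B

By (5.2), the mean of $-\det B$ over a whole flat is $(\operatorname{Re}F)^2$. We first modify $B$ so as to gain $(\operatorname{Im}F)^2$ as well. We then choose $k$ to spread the gain over the flat.

Let $0<\eta<\pi/8$. Choose a smooth even $\frac\pi2$-periodic function $\chi(r)$, with values in $[0,1]$, such that
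$$\chi=0\ \text{ for }\varrho\le\eta/2,\qquad\chi=1\ \text{ for }\varrho\ge\eta,\qquad|\partial_r\chi|\le C/\eta,\qquad|\partial_r^2\chi|\le C/\eta^2 .$$
In this section, constants do not depend on $\eta$ or on the flat.

**The tensor $h$.** On $P^\circ$ the function $F=\langle Q_1(\partial_t,\partial_t)\rangle$ is smooth and admissible. So $\chi F\,dr^2$ extends to a smooth admissible tensor $Q_3$ with compact support in $P^\circ$. It is Codazzi on every flat, because its coefficient there depends only on $r$. Put
$$Q=Q_1-Q_2-i\eta\,Q_1+i\eta^{-1}Q_3,\qquad h=\tfrac12\operatorname{Im}Q .$$
Then $h$ is smooth, horizontal, $V$-invariant and Codazzi on every flat. Since $Q'=2iQ$, on a flat we have
$$h'=\operatorname{Re}Q=B+\eta\operatorname{Im}\varphi\;dt^2-\eta^{-1}\chi\operatorname{Im}F\;dr^2 .$$
Expanding the determinant and using (5.2) gives
$$-\det h'=(\operatorname{Re}F)^2+\chi(\operatorname{Im}F)^2+\partial_r^2\psi+U_0+\chi U_1-\eta B_{rr}\operatorname{Im}\varphi, \tag{6.1}$$
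where
$$U_1=\operatorname{Im}F\,\big(\eta^{-1}B_{tt}+\operatorname{Im}\varphi-\operatorname{Im}F\big),\qquad\langle U_1\rangle=0 .$$

**The tensor $k$.** On $P^\circ$, let $n$ solve $\partial_t^2n=U_0+U_1$ with $\langle n\rangle=0$. The tensor
$$k_1=\chi\psi\,dt^2+\chi n\,dr^2$$
extends to a smooth horizontal $V$-invariant tensor with compact support in $P^\circ$. It satisfies
$$\Lambda k_1=-\partial_r^2(\chi\psi)-\chi(U_0+U_1).$$
Adding this to (6.1), we find
$$\Lambda k_1-\det h'=|F|^2-\eta B_{rr}\operatorname{Im}\varphi+\mathcal E, \tag{6.2}$$
where
$$\mathcal E=\partial_r^2\big((1-\chi)\psi\big)+(1-\chi)\big(U_0-(\operatorname{Im}F)^2\big).$$
The error $\mathcal E$ vanishes for $\varrho\ge\eta$. By (5.3) and the bounds on $\chi$, we have $|\mathcal E|\le C_0$, with $C_0$ independent of $\eta$.

It remains to absorb this bounded error, which is supported on thin strips. Choose a smooth even $\frac\pi2$-periodic function $\xi(r)$, with values in $[0,1]$, that equals $1$ for $\varrho\le\eta$ and $0$ for $\varrho\ge2\eta$. Its mean $\bar\xi$ over a period is at most $8\eta/\pi$. Let $m(r)$ be an even $\frac\pi2$-periodic solution of
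$$\partial_r^2m=C_0(\xi-\bar\xi).$$
Near each $r_0\in\frac\pi2\mathbb Z$, the function $m$ is a polynomial in $(r-r_0)^2$. So it defines a smooth function on $P$. The real tensor $\alpha\bar\alpha$ descends to a smooth horizontal $V$-invariant tensor on $P$, and it restricts to $dt^2$ on every flat. Put
$$k=k_1-m\,\alpha\bar\alpha .$$

Then $\Lambda k=\Lambda k_1+C_0(\xi-\bar\xi)$. Since $\mathcal E+C_0\xi\ge0$, equation (6.2) and Lemma 5.1 give
$$\Lambda k-\det h'\ \ge\ |F|^2-\eta\,|B_{rr}\operatorname{Im}\varphi|-C_0\bar\xi\ \ge\ c_0-C\eta$$
at every point of every flat. Fix $\eta$ so small that $c_0-C\eta>0$.

By Lemma 4.1 and Proposition 3.1, the metric
$$G=\gamma+sh+\frac{s^2}{2\varepsilon^2}\,k+\ell_\varepsilon^2\theta^2$$
has positive sectional curvature if first $\varepsilon>0$ and then $s\ne0$ are chosen small enough. Each of $\gamma$, $\theta$, $\ell_\varepsilon$, $h$ and $k$ is $V$-invariant, so $V$ is a Killing field of $G$. This proves Theorem B and, by Section 2, Theorem A. ∎
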